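\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\lra}{\longrightarrow}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\ee}{\mathbf e}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cg}{\operatorname{cov.gon}}

\numberwithin{equation}{section}

\begin{document}

\baselineskip=15pt

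\title[Theta functions and gonality]{Theta functions and the gonality of curves on the moduli space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{14K10, 14K25, 14E08, 14H51, 11F46}

\keywords{Theta function, Thetanullwert map, covering gonality, moduli space of abelian varieties}

\begin{abstract}
For $g\leq 5$ the general principally polarized abelian variety of dimension $g$ is a Prym variety, and the moduli space $A_g$ is covered by rational curves. We prove that for large $g$ every curve through a very general point of $A_g$ has gonality at least $\exp(c\sqrt{g\log g})$. The same bound follows for the covering genus and the degree of irrationality of $A_g$. The proof rests on Riemann's quartic relations among theta constants. These live on a cover of $A_g$ of very large degree. Using theta series of unimodular lattices we show that passing to this cover costs far less than its degree.
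\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $Z$ be an irreducible complex variety. A \emph{covering family} of curves on $Z$ is a family $\mathcal B\to S$ of smooth connected projective curves, with a dominant rational map $\mathcal B\dashrightarrow Z$ that does not contract the general fibre. The \emph{covering gonality} $\cg(Z)$ is the least gonality of the general fibre of such a family. Equivalently, it is the least gonality of a curve through a very general point of $Z$. It equals $1$ exactly when $Z$ is uniruled. It is a lower bound for the \emph{degree of irrationality}, the least degree of a dominant map $Z\dashrightarrow\PP^{\dim Z}$; see \cite{BDELU}.

We are concerned with the moduli space $A_g$ of principally polarized abelian varieties. One of the main reasons for studying Prym varieties is that they describe the general point of $A_g$ for $g\leq5$. This led to the unirationality of $A_4$ and $A_5$ \cite{Cl,Do}. On the other hand $A_g$ is of general type for $g\geq7$ \cite{Ta,Mu2}. So in higher dimension no construction of the general abelian variety can depend rationally on free parameters, and one wants to know how far from rational it must be. Donagi asked for bounds on the measures of irrationality of $A_g$ and of the moduli space of curves $M_g$ \cite[Problem 4.4]{BDELU}. For $A_g$ the problem splits into two questions.

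\begin{question}\label{q1}
Does $\cg(A_g)$ tend to infinity faster than every polynomial in $g$?
\end{question}

\begin{question}\label{q2}
What is the order of magnitude of $\log\cg(A_g)$?
\end{question}

Lower bounds for the gonality of curves on Siegel modular varieties with level structure are given in \cite{HT,Br}. They grow with the level and say nothing about $A_g$ itself. For $M_g$, Farkas has recently proved a linear lower bound on the covering genus \cite{Fa}. Upper bounds for moduli of K3 surfaces are found in \cite{ABL}. We know of no lower bound for $\cg(A_g)$ in the literature that grows faster than a polynomial.

Our starting point is the paper \cite{BGV} of Biswas, Ghigi and Vai. They express the variation of the Prym projective structure by means of a Thetanullwert map. Such a map is defined only on a finite cover of the moduli space, and their application consists in deciding what descends from a cover. We apply the same kind of map to the birational problem above, where descent is again the central issue. Projective structures themselves will not be needed. We prove the following.

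\begin{theorem}\label{main}
There is a constant $c>0$ such that for all sufficiently large $g$
$$\cg(A_g)\ \geq\ \exp\big(c\sqrt{g\log g}\,\big).$$
\end{theorem}

So Question \ref{q1} has a positive answer. The bound passes to the degree of irrationality, to the covering genus, and to every construction of the general abelian variety from rational parameters (Corollary \ref{cor:final}).

Theorem \ref{main} comes from a statement about individual curves. Let $X=A_g(32)$ be the moduli space with full symplectic level $32$ structure. Let $\overline X$ be a smooth projective toroidal compactification with normal crossings boundary, and $\EE$ its Hodge bundle. The logarithmic tangent bundle of $\overline X$ is $\mathcal T=\Sym^2\EE^*$; see \cite{FC}.

\begin{theorem}\label{tangent}
There is a constant $c_0$ and, for all sufficiently large $g$, a dense Zariski open set $A_g^\circ\subset A_g$ with the following property. Let $B$ be a smooth projective curve of gonality $p$ with a nonconstant rational map to $A_g^\circ$. Let $B'$ be the smooth projective model of a component of $B\times_{A_g}X$ dominating $B$, and $\iota:B'\to\overline X$ the induced map. Then the tangent direction of $B'$ lies in a subbundle $T\subset\iota^*\mathcal T$ such that
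$$\rk T\ \leq\ \log_2(24p),\qquad \deg T\ \geq\ -c_0\sqrt{\frac g{\log g}}\ \log_2(24p)\ \deg\iota^*\EE .$$
\end{theorem}

If $B$ is general in a covering family, every subbundle containing the tangent direction has degree at most $-(g+1)\deg\iota^*\EE$. Comparing the two bounds gives Theorem \ref{main}.

We outline the proof of Theorem \ref{tangent}. A count of hypersurfaces vanishing to high order along a curve of gonality $p$ in projective space shows that the curve behaves, to first order, as if it lay on a variety of dimension $O(\log p)$ with small canonical class. Every equation of low degree of the curve vanishes to first order on this variety. The image of a Thetanullwert map is defined by Riemann's quartic relations, so this is what we need. But the relations live on $X$, and the gonality of $B'$ can exceed that of $B$ by a factor exponential in $g^2$. This would destroy the estimate.

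We therefore make the count on $B$ and transport its conclusion to $B'$. This requires functions with few poles that single out any one torsion point of the abelian variety. Theta series of even unimodular lattices of rank about $\sqrt{g/\log g}$ are numerous enough to separate the torsion points generically. An averaging argument then isolates most torsion points with controlled poles, and the group law extends this from most points to all of them.

Our method does not settle Question \ref{q2}. In particular we do not know whether $\cg(A_g)$ grows exponentially.

The sections follow the steps just described. Section 2 contains the count of hypersurfaces. In Section 3 its conclusion is carried to a Galois cover, under a spanning hypothesis. In Section 4 we verify this hypothesis with theta series. In Section 5 we use Riemann's relations, estimate the Thetanullwert map at the boundary, and prove the two theorems.

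Throughout $\ee(t)=\exp(2\pi\sqrt{-1}\,t)$. Constants implied by $O(\cdot)$ are absolute unless otherwise stated.

\section{Slopes and gonality}

We first collect some facts on Harder--Narasimhan filtrations. Then we bound the conormal bundle of a projective curve in terms of its gonality.

\subsection{Preliminaries on slopes}

Let $B$ be a smooth projective curve with function field $K$. For a finite dimensional complex vector space $U$ put $U_K=U\otimes_\C K$. We identify $K$--subspaces $W\subset U_K$ with subbundles of $U\otimes\OO_B$. Thus $\deg W\leq0$, and the annihilator $W^\perp\subset U_K^*$ has the same degree as $W$.

Let $\Delta\geq0$. A vector bundle is \emph{$\Delta$--bounded} if all its Harder--Narasimhan slopes are at least $-\Delta$. This property passes to direct sums and to saturations of images. The tensor product of a $\Delta$--bounded and a $\Delta'$--bounded bundle is $(\Delta+\Delta')$--bounded. Harder--Narasimhan filtrations commute with finite pullback. See \cite[\S6.4]{La} for these facts.

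Let $S$ be a bundle with slopes $-\nu_1,\dots,-\nu_n$, repeated according to rank. Denote by $S^\Delta$ the step of its filtration formed by the slopes $\geq-\Delta$. Every map from a $\Delta$--bounded bundle to $S$ lands in $S^\Delta$. Set
$$h_\Delta(S)\ :=\ \sum_j\min(\nu_j,\Delta)\ =\ -\deg S^\Delta+\Delta\rk(S/S^\Delta).$$
Every subsheaf lies below the Harder--Narasimhan polygon, so
\begin{equation}\label{hmin}
h_\Delta(S)\ \leq\ -\deg W+\Delta\rk(S/W)\qquad\text{for every subsheaf }W\subset S.
\end{equation}

\begin{lemma}\label{kernel}
Let $S$ be $\Delta$--bounded and let $L$ be a line bundle of degree at most $b$, where $b\geq0$. The kernel $S'$ of any map $S\to L$ is $(2\Delta+b)$--bounded.
\end{lemma}

\begin{proof}
If $W\subset S'$ is a subbundle of corank $r\geq1$, then
$$\deg(S'/W)\ \geq\ \deg(S/W)-b\ \geq\ -(r+1)\Delta-b\ \geq\ -r(2\Delta+b).\qedhere$$
\end{proof}

\subsection{The conormal bundle of a curve of small gonality}

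Fix a nonzero $\C$--derivation $\partial$ of $K$. Let $U\subset K$ be a finite dimensional complex subspace containing $1$. On $U_K$ there are two $K$--linear forms,
$$\ev(u\otimes a)=au,\qquad \partial(u\otimes a)=a\,\partial u .$$
Put $N=\ker\ev\cap\ker\partial$. Let $L$ be the line bundle generated by $U$.

The next proof counts sections on the infinitesimal neighbourhoods of a curve with positive normal bundle. The device is classical; for quantitative forms of it see \cite{No} and \cite[Chapter 1]{BC}. Multiplicative gonality bounds for general complete intersections were obtained by a different method in \cite{CCZ}.

\begin{proposition}\label{count}
Let $B$ have gonality $p$, and let $\Delta>0$ satisfy $\Delta\geq\deg L$. Then $h_\Delta(N)\leq\Delta\log_2(6p)$. In particular
$$\rk\,(N^\Delta)^\perp\ \leq\ \log_2(24p),\qquad \deg\,(N^\Delta)^\perp\ \geq\ -\Delta\log_2(24p).$$
\end{proposition}

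\begin{proof}
If $U=\C$, then $N=0$ and there is nothing to prove. Otherwise put $n=\dim U-1$ and $d=\deg L>0$. Let $\psi:B\to\PP^n$ be the map given by $U$, and let $\phi:B\to\PP^1$ have degree $p$. Consider the bundle of rank $n$
$$\mathcal C\ :=\ \ker\big(\phi^*\Omega_{\PP^1}\oplus\psi^*\Omega_{\PP^n}\lra\Omega_B\big).$$
The second projection embeds $\mathcal C\otimes L$ in $\psi^*\Omega_{\PP^n}\otimes L=\ker\ev\subset U\otimes\OO_B$. Hence the slopes $-\nu_j$ of $\mathcal C\otimes L$ are nonpositive. The slopes of $\mathcal C$ are $-\mu_j$, with $\mu_j=d+\nu_j$.

Put $t=d/(np)$ and let $a$ be a large integer such that $at\in\Z$. Filter $H^0(\PP^1\times\PP^n,\OO(at,a))$ by the order of vanishing at the generic point of the image of $B$. Let $M$ be the pullback of $\OO(at,a)$ to $B$; it has degree $a(d+tp)$. If a section has order exactly $m$, its derivatives of order less than $m$ vanish along the whole curve. So its $m$--th Taylor coefficient is a nonzero regular section of $\Sym^m(\phi^*\Omega_{\PP^1}\oplus\psi^*\Omega_{\PP^n})\otimes M$. It lies in the subbundle $\Sym^m\mathcal C\otimes M$, because it does so generically. Thus the $m$--th graded piece injects into $H^0(B,\Sym^m\mathcal C\otimes M)$.

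A semistable bundle of slope $\mu$ has at most $\max(0,\mu+1)$ independent sections per unit of rank. Therefore
$$(at+1)\binom{a+n}n\ \leq\ \sum_{\alpha\in\Z_{\geq0}^n}\max\Big(0,\ a(d+tp)+1-\sum_j\alpha_j\mu_j\Big).$$
Dividing by $a^{n+1}$ and letting $a\to\infty$ gives
$$\frac t{n!}\ \leq\ \frac{(d+tp)^{n+1}}{(n+1)!\,\prod_j\mu_j},\qquad\text{that is,}\qquad \prod_j\Big(1+\frac{\nu_j}d\Big)\ \leq\ \Big(1+\frac1n\Big)^np\ \leq\ 3p .$$
Since $d\leq\Delta$ and $\log_2(1+s)\geq\min(s,1)$ for $s\geq0$, we get $h_\Delta(\mathcal C\otimes L)\leq\Delta\log_2(3p)$.

Now $N$ is the kernel of the first projection $\mathcal C\otimes L\to\phi^*\Omega_{\PP^1}\otimes L$, whose target has degree at most $d$. Applying \eqref{hmin} to $N\cap(\mathcal C\otimes L)^\Delta\subset N$ gives $h_\Delta(N)\leq h_\Delta(\mathcal C\otimes L)+d$. This proves the first assertion. The second follows, because both terms of $h_\Delta(N)=-\deg N^\Delta+\Delta\rk(N/N^\Delta)$ are nonnegative and $N$ has codimension at most $2$ in $U_K$.
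\end{proof}

\section{Passing to a Galois cover}

Here we carry Proposition \ref{count} to a cover of $B$ on which torsion points are defined. The degree of the cover does not appear in the result, Proposition \ref{lift}.

\subsection{The setting}

Let $g\geq3$. Set
$$H:=(\Z/32\Z)^{2g},\qquad Y_m:=H^m/\{\pm1\},\qquad Y^\circ:=(H\setminus2H)/\{\pm1\}\ \subset\ Y_1.$$
Let $B'\to B$ be a possibly ramified Galois cover with group $G$ and function field $F$. Suppose given a homomorphism $G\to\Aut(H)/\{\pm1\}$, so that $G$ acts on the sets above. \emph{All degrees on $B'$ are divided by $|G|$.} Fix a $G$--invariant effective divisor $P$ on $B'$ of degree $\delta>0$.

For a finite $G$--set $Y$, let $U_j(Y)$ be the complex vector space of $G$--equivariant maps $Y\to H^0(B',\OO(jP))\subset F$. When $Y$ is a point we write $U_j$; this is a subspace of $K$. We will use the following $\C$--linear or bilinear operations:
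\begin{itemize}
\item pointwise product, pullback by maps of $G$--sets, and extension by zero;
\item the trace $\tr:U_j(Y)\to U_j$, given by summing over $Y$;
\item the convolution $U_i(Y_1)\otimes U_j(Y_1)\to U_{i+j}(Y_1)$, given by
$$(u*u')(c)=\sum_{a\in H}u(a)\,u'(c-a).$$
\end{itemize}
Extend $\partial$ to $F$. All the operations, and the forms $u\mapsto u(y)$ and $u\mapsto\partial u(y)$, are extended $F$--linearly to $U_j(Y)_F$. The Leibniz rule remains valid. In this section we assume that
\begin{equation}\label{span}
\text{the evaluation map}\quad U_1(Y^\circ)_F\lra F^{Y^\circ}\quad\text{is surjective.}
\end{equation}

\subsection{Isolating a torsion point}

By \eqref{span} there are elements supported at any given point of $Y^\circ$. We need such elements inside bounded subbundles. The passage from most points to all points in Step 2 below is modelled on the self--correction of linear functions \cite{BLR}.

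\begin{lemma}\label{isolate}
There is an effective divisor $D$ on $B'$ of degree $O(\delta)$ and, for each $y\in Y_8$, an $O(\delta)$--bounded subspace $E_y\subset U_{288}(Y_8)_F$ such that:
\begin{enumerate}
\item the elements of $E_y$ vanish at all $y'\neq y$;
\item the image of $E_y\to\OO(288P)$, $w\mapsto w(y)$, contains $\OO(-D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Delta=20\delta$.

\emph{Step 1: most points of $Y^\circ$.} For $Z\subset Y^\circ$ let $S_Z\subset U_1(Y^\circ)_F$ consist of the elements vanishing on $Z$. Put $W_Z=S_Z^\Delta$ and $h(Z)=h_\Delta(S_Z)$. Then $h(\emptyset)=0$ and $h(Z)\geq0$.

Let $y\notin Z$. By \eqref{span}, $S_{Z\cup\{y\}}$ has codimension one in $S_Z$. Call $(Z,y)$ \emph{bad} if evaluation at $y$ vanishes on $W_Z$; in that case put $D_{Z,y}=0$. Otherwise the image of $W_Z\to\OO(P)$ is $\OO(P-D_{Z,y})$ for an effective divisor $D_{Z,y}$. Applying \eqref{hmin} to $W_Z\cap S_{Z\cup\{y\}}$ gives
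\begin{equation}\label{step}
h(Z\cup\{y\})-h(Z)\ \leq\ \begin{cases}-\Delta&\text{if $(Z,y)$ is bad,}\\ \delta-\deg D_{Z,y}&\text{otherwise.}\end{cases}
\end{equation}

Choose a total order on $Y^\circ$ and a point $y\in Y^\circ$, uniformly and independently. Let $Z$ be the set of predecessors of $y$, and $Z'$ the set of its successors. Summing \eqref{step} along each order, we find
$$\Delta\cdot\operatorname{Prob}\big((Z,y)\text{ is bad}\big)+\operatorname{Mean}(\deg D_{Z,y})\ \leq\ \delta .$$
Let $D_0$ be the integral part of the $\Q$--divisor $20\operatorname{Mean}(D_{Z,y})$. Then $\deg D_0\leq20\delta$.

Fix a point $x\in B'$. By Markov's inequality, the probability that $(Z,y)$ is bad or that $\ord_xD_{Z,y}>\ord_xD_0$ is at most $1/10$. The same holds for $(Z',y)$, which has the same distribution. So for at least $4/5$ of the points $y\in Y^\circ$ there is a partition $Y^\circ\setminus\{y\}=Z\sqcup Z'$ for which neither pair has either defect.

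Say that a point $y$ of a $G$--set $Y$ is \emph{$j$--isolated at $x$} if some $j\Delta$--bounded subspace of $U_j(Y)_F$ consists of elements vanishing off $y$, and has a local section $w$ at $x$ with
$$\ord_xw(y)\ \leq\ j\ord_xD_0.$$
Here $w(y)$ is regarded as a rational function. The products $W_Z\cdot W_{Z'}$ show that at least $4/5$ of the points of $Y^\circ$ are $2$--isolated at $x$. By extension by zero, they are $2$--isolated as points of $Y_1$.

\emph{Step 2: all points of $Y_1$.} The elements of $H$ whose class is $2$--isolated at $x$ have density at least $\frac45(1-4^{-g})>\frac34$. Fix $c\in H$. For more than half of all $a\in H$, both $a$ and $c-a$ are $2$--isolated at $x$. Convolving the two corresponding subspaces gives a $4\Delta$--bounded subspace of $U_4(Y_1)_F$ supported on $\{\pm c,\pm(2a-c)\}$. Moreover $(w*w')(c)$ is a positive integer multiple of $w(a)w'(c-a)$.

On these $a$, the element $2a-c$ takes more than $|2H|/2>2$ values. Choose two of them, $a$ and $a'$, with $2a-c\neq\pm(2a'-c)$. The product of the two resulting subspaces is supported at $\pm c$ alone. Hence every point of $Y_1$ is $8$--isolated at $x$.

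\emph{Step 3: all points of $Y_8$.} The $36$ equivariant maps $Y_8\to Y_1$ sending $(a_1,\dots,a_8)$ to $a_i$ and to $a_i+a_j$, $i<j$, separate points. Indeed $a_i-a_j=\pm(a_i+a_j)$ forces $2a_i=0$ or $2a_j=0$. Pulling back and multiplying, we see that every $y\in Y_8$ is $288$--isolated at every $x$. Let $E_y$ be the sum over $x$ of the subspaces so obtained, and let $D=288D_0$. The subspace $E_y$ is $288\Delta$--bounded and has the required properties.
\end{proof}

\subsection{The tangent direction on the cover}

\begin{proposition}\label{lift}
Assume \eqref{span}. Let $p$ be the gonality of $B$, and let $\Psi\in U_1(Y_8)$. There is a subspace $T\subset F^{Y_8}$ such that:
\begin{enumerate}
\item $T$ contains the vector $(\partial\Psi(y))_y$;
\item $\rk T\leq\log_2(24p)$ and $\deg T\geq-O(\delta)\log_2(24p)$;
\item if $c\in H^0(B',\OO(P))^{Y_8}$ satisfies $\sum_yc_y\,\partial\Psi(y)=0$, then $c$ annihilates $T$.
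\end{enumerate}
\end{proposition}

\begin{proof}
Put $U=U_{577}\subset K$. The line bundle it generates on $B$ has degree at most $577\delta$. Let $N\subset U_K$ be as in Section 2. We use the same letters for bundles on $B$ and for their pullbacks to $B'$.

For $y\in Y_8$, the element $\Psi_y:=\Psi\otimes1-1\otimes\Psi(y)$ is a global section of $U_1(Y_8)\otimes\OO(P)$. It satisfies $\Psi_y(y)=0$ and $\partial\Psi_y(y)=\partial\Psi(y)$. On $E_y\otimes E_y\otimes\OO(-P)$ define two maps of sheaves,
\begin{align*}
\alpha_y(w\otimes w'\otimes a)&:=a\tr(ww'\Psi_y)\ \in\ U\otimes\OO_{B'},\\
\beta_y(w\otimes w'\otimes a)&:=a\,w(y)w'(y)\ \in\ \OO(575P).
\end{align*}
At each $y'\neq y$ both $w$ and $w'$ vanish, and at $y$ the factor $\Psi_y$ vanishes. So the Leibniz rule gives
\begin{equation}\label{leibniz}
\ev\circ\,\alpha_y=0,\qquad \partial\circ\alpha_y=\partial\Psi(y)\cdot\beta_y .
\end{equation}
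The image of $\beta_y$ contains $\OO(-D')$, where $D'=2D+P$. By Lemma \ref{kernel} its kernel is $O(\delta)$--bounded. Choose $\Delta=O(\delta)$ so that all these kernels are $\Delta$--bounded, $\Delta\geq577\delta$ and $\Delta\geq\deg(D'+P)$. Put $W=N^\Delta$.

By \eqref{leibniz}, $\alpha_y$ sends $\ker\beta_y$ into $N$, hence into $W$. So the $\alpha_y$ induce a map
$$\overline\alpha\ :\ \OO(-D')^{Y_8}\ \lra\ (U\otimes\OO_{B'})/W$$
such that $\ev(\overline\alpha(c))=0$ and $\partial(\overline\alpha(c))=\sum_yc_y\,\partial\Psi(y)$. Let $T$ be the generic image of the transpose $W^\perp\to\OO(D')^{Y_8}$. Since $\partial\in W^\perp$, (1) holds.

The kernel of the transpose is a subsheaf of a trivial bundle. So the image sheaf has degree at least $\deg W^\perp$, and
$$\deg T\ \geq\ \deg W^\perp-\rk T\cdot\deg D'.$$
Now (2) follows from Proposition \ref{count}.

If $c$ is as in (3), then $\overline\alpha$ maps $\OO(-D'-P)\,c$ to $N/W$. All slopes of $N/W$ are less than $-\Delta$, so this map is zero. This proves (3).
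\end{proof}

\section{Theta series of lattices and torsion points}

We now produce the modular forms that will give \eqref{span}; the result is Theorem \ref{spanning}. We first select many unrelated lattices. A fourth moment computation shows that their theta series span a positive proportion of all functions on $H$. Products of boundedly many series then suffice.

\subsection{Preliminaries on theta series}

The group $\Gamma=\Sp(2g,\Z)$ acts on the Siegel space $\HH_g$. It acts on $\Z^{2g}$, and so on $H$, by the inverse transpose. Let $Y$ be a finite $\Gamma$--set. A \emph{modular form of weight $k$ indexed by $Y$} is a family $(s_y)_{y\in Y}$ of holomorphic functions on $\HH_g$ such that
$$s_{\gamma y}(\gamma\tau)=\det(C\tau+D)^ks_y(\tau)\qquad\text{for }\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Gamma .$$

All lattices are positive definite, and the norm of a vector $v$ is $v\cdot v$. For a $g$--tuple $\ell$ of vectors put $\tau[\ell]=\sum_{i,j}\tau_{ij}\,\ell_i\cdot\ell_j$. Let $\Lambda$ be even unimodular of rank $n$. For $z,z'\in\Lambda_\Q^g$ set
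$$\theta_\Lambda[z,z'](\tau)\ :=\ \sum_{\ell\in\Lambda^g+z}\ee\big(\tfrac12\tau[\ell]+(\ell-\tfrac12z)\cdot z'\big).$$
This is an even function of $(z,z')$. Adding $\mu\in\Lambda^g$ to $z$ multiplies it by $\ee(-\frac12\mu\cdot z')$. Adding $\mu$ to $z'$ multiplies it by $\ee(\frac12z\cdot\mu)$. It satisfies
\begin{equation}\label{transf}
\theta_\Lambda[\gamma(z,z')](\gamma\tau)\ =\ \det(C\tau+D)^{n/2}\,\theta_\Lambda[z,z'](\tau).
\end{equation}
This is immediate for the translations in $\Gamma$, and it is Poisson summation for $\tau\mapsto-\tau^{-1}$. In particular
$$f\ :=\ \theta_{E_8}[0,0]$$
is a modular form of weight $4$ for $\Gamma$.

\subsection{A large set of lattices}

Let $M$ be a lattice of rank $m$. A \emph{rational isometry} of $M$ is an isometry $\gamma$ of $M_\Q$. Its \emph{index} is
$$I(\gamma)\ :=\ [M:M\cap\gamma^{-1}M]\ =\ I(\gamma^{-1}).$$
A lattice of rank $m$ has at most $I^m$ sublattices of index $I$, and its automorphism group injects into $\operatorname{GL}(m,\Z/3\Z)$. Hence
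\begin{equation}\label{numiso}
\#\{\gamma\mid I(\gamma)=I\}\ \leq\ 3^{m^2}I^{2m}.
\end{equation}

We use three classical facts. Let $8\mid n$, and give each class $\Lambda$ of even unimodular lattices of rank $n$ the weight $1/|\Aut\Lambda|$.
\begin{enumerate}
\item[(a)] The total weight is $\frac{|B_{n/2}|}n\prod_{j=1}^{n/2-1}\frac{|B_{2j}|}{4j}=\exp(\frac14n^2\log n+O(n^2))$, where the $B_j$ are the Bernoulli numbers \cite[Chapter V]{Se}.
\item[(b)] The weighted mean of the number of vectors of norm $2t$ is
$$\frac{(2\pi)^{n/2}\,\sigma_{n/2-1}(t)}{(n/2-1)!\,\zeta(n/2)}$$
\cite[Chapter VII]{Se}. So the mean number of nonzero vectors of norm at most $0.9\,n/(2\pi e)$ is $O(n\cdot0.9^{n/2})$. This is the argument of Conway and Thompson.
\item[(c)] A lattice of rank $j$ and determinant $q$ has a nonzero vector of norm at most $(1.744+o(1))\,q^{1/j}j/(2\pi e)$, where $o(1)$ refers to $j\to\infty$ \cite{KL}, \cite[Chapter 1]{CS}.
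\end{enumerate}

\begin{lemma}\label{lattices}
Fix $I_0$. For $8\mid n$ and $n\to\infty$ there is a set $\mathscr S$ of at least $\exp(\frac14n^2\log n-O(n^2))$ even unimodular lattices of rank $n$ with the following property. If $\Lambda\neq\Lambda'$ lie in $\mathscr S$, every rational isometry of $\Lambda\oplus\Lambda'$ of index at most $I_0$ preserves $\Lambda_\Q$ and $\Lambda'_\Q$.
\end{lemma}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $I_0$. By (a) and (b) there are at least $\exp(\frac14n^2\log n-O(n^2))$ classes $\Lambda$ with minimal norm greater than $0.9\,n/(2\pi e)$. We have $1.744/2<0.9$. So by (c), for large $n$, such a lattice satisfies:
\begin{equation}\label{nosub}
\text{$\Lambda$ has no nonzero sublattice of rank $\leq n/2$ and bounded determinant.}
\end{equation}

Let $\Lambda,\Lambda'$ be two such lattices, and $\gamma$ a rational isometry of $\Lambda\oplus\Lambda'$ of index at most $I_0$. Let $\pi$ be the projection to $\Lambda_\Q$. The operator $A=\pi\gamma^{-1}\pi\gamma$ on $\Lambda_\Q$ is self-adjoint, with spectrum in $[0,1]$. It maps a sublattice of index at most $I_0^2$ into $\Lambda$. Hence $A'=A-A^2$ has spectrum in $[0,\frac14]$ and maps a sublattice of index $q\leq I_0^4$ into $\Lambda$.

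Let $\Lambda_0=\Lambda\cap\operatorname{Im}A'$ have rank $j$. The operator $A'$ embeds a sublattice of $\Lambda_0$ of index at most $q$ into $\Lambda_0$. Comparing covolumes gives $4^j\leq q$. The orthogonal projection of $\Lambda$ to $\operatorname{Im}A'$ is $\Lambda_0^*$, so $qA'$ embeds $\Lambda_0^*$ into $\Lambda_0$. This gives $\det\Lambda_0\leq q^j$. By \eqref{nosub} we conclude that $A'=0$.

So $A$ is a projector, and $(\Lambda\cap\ker A)\oplus(\Lambda\cap\operatorname{Im}A)$ has index at most $I_0^2$ in $\Lambda$. Both summands have bounded determinant. By \eqref{nosub} one of them is zero. If $A=1$, then $\gamma$ preserves $\Lambda_\Q$, and so also $\Lambda'_\Q$. If $A=0$, then $\gamma\Lambda_\Q=\Lambda'_\Q$, and $\Lambda$ and $\Lambda'$ have isometric sublattices of index at most $I_0$. For given $\Lambda$ this happens for at most $I_0^{2n+1}$ classes $\Lambda'$. We obtain $\mathscr S$ by choosing classes one at a time and discarding those related to the ones already chosen.
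\end{proof}

\subsection{Moments of theta series}

Let $M$ be an even lattice of rank $m$. For $\alpha\in(M^*/M)^g$ put $\theta_{M,\alpha}(\tau)=\sum_{\ell\in\alpha}\ee(\frac12\tau[\ell])$. For a rational isometry $\gamma$ and cosets $a,b\in M^*/M$, let $w_\gamma(a,b)$ be the density in $a$ of the set $a\cap\gamma^{-1}b$. Then
\begin{equation}\label{wgamma}
w_\gamma(a,b)\in\{0,1/I(\gamma)\},\qquad \sum_bw_\gamma(a,b)\leq1 .
\end{equation}
For $t>0$, denote by $\operatorname{Mean}_t$ the mean over $\operatorname{Re}\tau$ of a periodic function restricted to $\operatorname{Im}\tau=t\cdot\mathrm{Id}$. The next lemma is an elementary relative of the Rallis inner product formula \cite{Ra}.

\begin{lemma}\label{inner}
If $m\geq2$ and $g\geq4m^2$, then
$$\lim_{t\to0}\ \big((2t)^m\det M\big)^{g/2}\operatorname{Mean}_t\big(\theta_{M,\alpha}\overline{\theta_{M,\beta}}\big)\ =\ \sum_\gamma\prod_{j=1}^gw_\gamma(\alpha_j,\beta_j),$$
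where $\gamma$ runs over the rational isometries of $M$.
\end{lemma}

\begin{proof}
Here the implied constants may depend on $M$ and $g$. The mean is the sum of $\exp(-2\pi t|\ell|^2)$ over the pairs $\ell\in\alpha$, $\ell'\in\beta$ having the same Gram matrix.

First consider the pairs with $|\ell|\leq R$ for which the entries of $\ell$ do not span $M_\Q$. Some $m-1$ entries span the others, and $\ell'$ is determined by $\ell$ and by its own entries in those $m-1$ positions. So there are $O(R^{2m^2+(m-1)g})=o(R^{mg})$ such pairs. They do not contribute to the limit.

For the other pairs, $\ell'=\gamma\ell$ for a unique $\gamma$. The contribution of a fixed $\gamma$ is a Riemann sum, which tends to $\prod_jw_\gamma(\alpha_j,\beta_j)$. The entries of $\ell$ lie in $M^*\cap\gamma^{-1}M^*$, which has index $I(\gamma)$ in $M^*$. A lattice containing $m$ independent vectors of length at most $R$ has $O(R^m/\text{covolume})$ points of length at most $R$. So the normalized contribution of $\gamma$ is $O(I(\gamma)^{-g})$, uniformly in $t$. This is summable by \eqref{numiso}, and we conclude by dominated convergence.
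\end{proof}

Put $\rho=32^2$, so that $|H|=\rho^g$.

\begin{proposition}\label{density}
Let $g$ be large and let $n$ be the least multiple of $8$ exceeding $11\sqrt{g/\log g}$. At some point of $\HH_g$, the modular forms of weight $n/2$ indexed by $Y_1$ span a subspace of $\C^{Y_1}$ of dimension at least $|H|/(3\rho^4)$.
\end{proposition}

\begin{proof}
Take $\mathscr S$ from Lemma \ref{lattices} with $I_0=2\rho^2$. We have $n^2=o(g)$ and $\frac14n^2\log n\sim\frac{121}8g$. Since $\frac{121}8>2\log\rho$, we have $|\mathscr S|\geq\rho^{2g}$ for large $g$.

For each $\Lambda\in\mathscr S$ choose $v\in\Lambda\setminus2\Lambda$ with $v\cdot v\equiv0\bmod2\rho$. This is possible because $\Lambda\otimes\Z_2$ contains a hyperbolic plane. Put $M=M_\Lambda=\{\ell\in\Lambda\mid\ell\cdot v\equiv0\bmod32\}$. Then $M^*=\Lambda+\Z\frac v{32}$, and $\ell+a\frac v{32}\mapsto(a,\ell\cdot v)$ identifies $M^*/M$ with $(\Z/32\Z)^2$. For $(a,b)\in H$ we have
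$$\theta_\Lambda\Big[\frac{av}{32},\frac{bv}{32}\Big]\ =\ \sum_{b'\in(\Z/32\Z)^g}\ee\Big(\frac{b\cdot b'}{32}\Big)\,\theta_{M,(a,b')} .$$
By \eqref{transf} the left-hand sides are the components of a modular form of weight $n/2$ indexed by $Y_1$. The linear transformation on the right is invertible and does not depend on $\Lambda$. So it is enough to bound from below the maximal rank $r$ on $\HH_g$ of the Hermitian matrix
$$S\ :=\ \sum_{\Lambda\in\mathscr S}\frac{\Theta_\Lambda\Theta_\Lambda^*}{|\Aut M_\Lambda|},\qquad \Theta_\Lambda:=(\theta_{M_\Lambda,\alpha})_{\alpha\in H}.$$
We use $(\tr S)^2\leq r\tr S^2$. Put $\kappa=((2t)^n\rho)^{g/2}$.

At least $|\Aut M|/\rho^2$ automorphisms of $M$ act trivially on $M^*/M$. All terms in Lemma \ref{inner} are nonnegative, so
\begin{equation}\label{first}
\lim_{t\to0}\kappa\operatorname{Mean}_t(\tr S)\ \geq\ |\mathscr S|\,\rho^{g-2}.
\end{equation}

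Next let $M=M_\Lambda$ and $M'=M_{\Lambda'}$. We have
$$|\Theta_{\Lambda'}^*\Theta_\Lambda|^2=\sum_{\alpha,\beta}\theta_{M\oplus M',(\alpha,\beta)}\,\overline{\theta_{M\oplus M',(\beta,\alpha)}}.$$
So Lemma \ref{inner} for $M\oplus M'$ gives
$$\lim_{t\to0}\kappa^2\operatorname{Mean}_t|\Theta_{\Lambda'}^*\Theta_\Lambda|^2=\sum_\gamma u(\gamma)^g,\qquad u(\gamma):=\sum_{a,b\in(\Z/32\Z)^2}w_\gamma\big((a,b),(b,a)\big).$$
By \eqref{wgamma}, $u(\gamma)\leq\rho^2/I(\gamma)$. By \eqref{numiso} and $n^2=o(g)$, the whole sum is at most $e^{o(g)}\rho^{2g}$. For the same reason the terms with $I(\gamma)\geq2\rho$ contribute at most $e^{o(g)}(\rho/2)^g$.

Suppose that $\Lambda\neq\Lambda'$ and $I(\gamma)<2\rho$. There are $e^{o(g)}$ such $\gamma$. Each has index at most $2\rho^2$ with respect to $\Lambda\oplus\Lambda'$. Hence $\gamma=\gamma_1\oplus\gamma_2$, and by \eqref{wgamma}
$$u(\gamma)\ =\ \sum_{a,b}w_{\gamma_1}(a,b)\,w_{\gamma_2}(b,a)\ \leq\ \frac\rho{\max(I(\gamma_1),I(\gamma_2))}.$$
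This is at most $\rho/2$ unless $\gamma\in\Aut M\times\Aut M'$. So for $\Lambda\neq\Lambda'$ and large $g$ the whole sum is at most $2\,|\Aut M|\,|\Aut M'|\,\rho^g$. Adding over all pairs,
\begin{equation}\label{second}
\lim_{t\to0}\kappa^2\operatorname{Mean}_t(\tr S^2)\ \leq\ 2|\mathscr S|^2\rho^g+|\mathscr S|\,e^{o(g)}\rho^{2g}\ \leq\ 3|\mathscr S|^2\rho^g.
\end{equation}
Now \eqref{first}, \eqref{second} and the Cauchy--Schwarz inequality give $r\geq\rho^{g-4}/3$.
\end{proof}

\subsection{Spanning all functions}

We need the linear form of Kneser's theorem, due to Hou, Leung and Xiang \cite{HLX}. Let $V,V'$ be nonzero subspaces of a finite separable field extension $\mathcal L$, and let $\mathcal L_0=\{a\in\mathcal L\mid aVV'\subset VV'\}$. Then $\mathcal L_0$ is a subfield and
$$\dim VV'\ \geq\ \dim V+\dim V'-\dim\mathcal L_0.$$

\begin{theorem}\label{spanning}
For large $g$ there is a positive integer $k=O(\sqrt{g/\log g})$ such that the modular forms of weight $4k$ indexed by $Y^\circ$ span $\C^{Y^\circ}$ at every point over a dense Zariski open subset of $A_g$.
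\end{theorem}

\begin{proof}
The group $\Gamma$ acts transitively on $Y^\circ$. So the equivariant maps $Y^\circ\to\C(X)$ form a field $\mathcal L$ of degree $|Y^\circ|$ over $\mathcal K=\C(A_g)$. Elements of $\mathcal L$ are linearly independent over $\mathcal K$ if and only if their values in $\C^{Y^\circ}$ are independent at a general point.

We first find a generator of $\mathcal L$. Let $v$ be a root of $E_8$. The functions $\psi_{(a,b)}=\theta_{E_8}[\frac{av}{32},\frac{bv}{32}]^{32}$ are the components of a modular form $\psi$ of weight $128$ indexed by $Y^\circ$. We claim that they are distinct. By transitivity it suffices to consider an equality $\psi_{(a,b)}=\psi_{(0,e_1)}$, where $e_1$ is the first basis vector. The constant terms show that $a=0$, and then that $\theta_{E_8}[0,\frac{bv}{32}]=\theta_{E_8}[0,\frac{e_1v}{32}]$. The coefficient of $\ee(\tau_{jj})$ in the left-hand side is
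$$126+112\cos s+2\cos2s,\qquad s=2\pi b_j/32,$$
which is a strictly increasing function of $\cos s$. Hence $b=\pm e_1$. This proves the claim, so $\psi/f^{32}$ generates $\mathcal L$ over $\mathcal K$.

Let $V\subset\mathcal L$ be the $\mathcal K$--span of $1$, of $\psi/f^{32}$, and of all $s/f^{n/8}$, where $s$ is the restriction to $Y^\circ$ of a form in Proposition \ref{density}. Since $|2H|=4^{-g}|H|$, we have $\dim V\geq|Y^\circ|/(3\rho^4)$ for large $g$.

Suppose that $V^{i+1}\neq\mathcal L$, and let $\mathcal L_0$ be its stabilizer. This is a proper subfield, so it does not contain $V$. Hence $\dim V\mathcal L_0\geq2\dim\mathcal L_0$. Kneser's theorem applied to $V^i$ and $V\mathcal L_0$ gives
$$\dim V^{i+1}\ \geq\ \dim V^i+\tfrac12\dim V.$$
Therefore $V^i=\mathcal L$ for $i=6\rho^4$. We take $k=6\rho^4\max(32,n/8)$.
\end{proof}

\section{Riemann's relations and Question \ref{q1}}

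Proposition \ref{lift} gives a subspace that satisfies the linearized equations of low degree. By Mumford's theorem on Riemann's relations, this subspace is tangent to the moduli space. An estimate at the boundary then compares its degree in projective space with its degree in $\mathcal T$, and the main results follow.

\subsection{The Thetanullwert map}

For $a\in\frac18\Z^g/\Z^g$ put
$$\vartheta_a(\tau)\ :=\ \sum_{n\in\Z^g+a}\ee(4\,n^t\tau n).$$
These are the values at the origin of the standard basis of theta functions of order $8$. We use the main theorem of \cite[\S6]{Mu1} for the type $(8,\dots,8)$; see also \cite[Theorems 2 and 3]{FLR}.

\begin{theorem}[Mumford]\label{mumford}
Let $\mathcal M\subset\PP^{8^g-1}$ be the subscheme defined by the linear relations $\vartheta_a=\vartheta_{-a}$ and by Riemann's quartic relations. The moduli scheme of abelian varieties with a symmetric theta structure of type $(8,\dots,8)$ is an open subscheme of $\mathcal M$. In particular $\tau\mapsto[\vartheta_a(\tau)]_a$ is a local isomorphism of complex spaces $\HH_g\to\mathcal M$.
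\end{theorem}

Let $V$ be the complex span of the functions $\vartheta_{a_1}\cdots\vartheta_{a_8}/f$. Choose orthogonal roots $v_1,\dots,v_8$ of $E_8$, and let $M=\bigoplus_i2\Z v_i$. Then $4E_8\subset M\subset E_8\subset M^*\subset\frac14E_8$, and the products $\vartheta_{a_1}\cdots\vartheta_{a_8}$ are exactly the series $\theta_{M,\alpha}$. Hence $V$ contains $1$, and by Poisson summation $V$ is stable under $\Gamma$.

Identify $H^8$ with $(E_8/32E_8)^{2g}$ and set
\begin{equation}\label{Psi}
\Psi(y)\ :=\ \theta_{E_8}[z/4,\,z'/4]\,/\,f\qquad\text{for }y=\pm(z,z')\in Y_8 .
\end{equation}
By \S4.1 this is a well defined equivariant map $Y_8\to\C(X)$. Expanding the indicator function of $M^g\subset E_8^g$ in characters shows that $V$ is contained in the span of the functions $\Psi(y)$.

\begin{lemma}\label{derivation}
Let $f(\tau)\neq0$. Let $\ell\in V^*$ satisfy $\ell(1)=0$, and suppose that
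$$\sum_i\big(u_i(\tau)\,\ell(u_i')+u_i'(\tau)\,\ell(u_i)\big)=0$$
whenever $u_i,u_i'\in V$ and $\sum_iu_iu_i'=0$ identically. Then $\ell$ is differentiation along a unique tangent vector at $\tau$.
\end{lemma}

\begin{proof}
Pull $\ell$ back to the space of forms of degree $8$ in the $\vartheta_a$. The cone over the Veronese variety is defined by quadrics, so $\ell$ is tangent to this cone. Thus there are numbers $\dot\vartheta_a$ such that $\ell(R(\vartheta)/f)=dR_{\vartheta(\tau)}(\dot\vartheta)/f(\tau)$ for every form $R$ of degree $8$.

Choose $b$ with $\vartheta_b(\tau)\neq0$, and take for $R$ an equation of $\mathcal M$ times a power of $\vartheta_b$. We see that $\dot\vartheta$ is tangent to the cone over $\mathcal M$. By Theorem \ref{mumford}, $\ell$ is the sum of a tangent vector and a multiple of evaluation at $\tau$. The multiple is zero since $\ell(1)=0$. The vector is unique because the Thetanullwert map is an immersion.
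\end{proof}

\subsection{The Thetanullwert map at the boundary}

Let $\iota:B'\to\overline X$ be a map from a smooth projective curve whose image meets $X$. Assume that neither $f$ nor any of the classical even theta constants vanishes identically on $B'$. Put $d=\deg\iota^*\EE$. Recall that modular forms of weight $k$ extend to sections of $(\det\EE)^k$ on $\overline X$ \cite{FC}.

\begin{lemma}\label{boundary}
There is an effective divisor $D_\infty$ on $B'$ of degree at most $64d$ with the following property. Let $\xi$ be a rational section of $\iota^*\mathcal T$ such that $\xi(u)$ is regular at a point $x$ for all $u\in V$. Then $\xi$ is a section of $\iota^*\mathcal T(D_\infty)$ near $x$.
\end{lemma}

\begin{proof}
Let $t$ be a local coordinate at $x$. The family of abelian varieties has semistable reduction. So in a suitable symplectic basis its period matrix is
$$\tau(t)=\frac{\log t}{2\pi\sqrt{-1}}\begin{pmatrix}Q&0\\0&0\end{pmatrix}+\begin{pmatrix}\sigma_{11}&\sigma_{12}\\ \sigma_{21}&\sigma_{22}\end{pmatrix}(t).$$
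Here $Q$ is a positive definite integral matrix of some size $r\geq0$, the matrix $\sigma$ is holomorphic, and $\sigma_{22}(0)\in\HH_{g-r}$. The standard frames of $\EE$ and of $\mathcal T$ extend over $t=0$; for $\mathcal T$ this is the frame $\partial/\partial\tau_{ij}$. Since $V$ is stable under $\Gamma$, we may work in this basis. Write vectors as $n=(n',n'')$, according to the blocks, and write $Q(n')$ for ${n'}^tQn'$.

Let $\Sigma\subset\Z^r$ be the set of vectors that minimize $Q$ in their class modulo $2$. It contains $0$ and spans $\Q^r$. Put
$$m_x:=\max_{\Sigma}Q,\qquad D_\infty:=\sum_xm_x\,x .$$

\emph{The degree of $D_\infty$.} For $\varepsilon\in(\Z/2\Z)^g$ let $\nu(\varepsilon)$ be the minimum of $Q(n')$ over $n\equiv\varepsilon$. The function $\sqrt\nu$ is subadditive, and its maximum $\sqrt{m_x}$ is attained at some $\varepsilon_0$. Pairing $\varepsilon$ with $\varepsilon+\varepsilon_0$, as in \cite{GMR}, shows that $\nu(\varepsilon)\geq m_x/4$ for at least $2^{g-1}$ values of $\varepsilon$. Each $\varepsilon$ is the upper row of at least $2^{g-1}$ even characteristics, and the corresponding theta constants have order at least $\nu(\varepsilon)/8$ in $t$. So the product of the eighth powers of all even theta constants vanishes at $x$ to order at least $4^{g-2}m_x$. It is a modular form for $\Gamma$ of weight $2^{g+1}(2^g+1)\leq4^{g+1}$. Hence $\deg D_\infty\leq64d$.

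\emph{A lower bound for derivatives.} Let $\eta=\eta_0+\sum\eta_{ij}\,\partial/\partial\tau_{ij}$ be an operator whose coefficients are holomorphic in $t$ and do not all vanish at $t=0$. We claim that
\begin{equation}\label{claim}
\ord_t(\eta\vartheta_a)\ \leq\ m_x\qquad\text{for some }a.
\end{equation}
We have
$$\eta\vartheta_a=\sum_{n\in\Z^g+a}R_t(n)\,t^{4Q(n')}\,\ee\big(4\,n^t\sigma(t)n\big),$$
where $R_t$ is a polynomial of degree at most $2$ and $R_0\neq0$. Take $a'=(n_1+n_2)/8$ with $n_1,n_2\in\Sigma$. The points $n_i/2$ lie in the Voronoi cell of $Q$, so $a'$ lies in its interior. Thus $a'$ is the unique minimum of $Q$ on $\Z^r+a'$. Also $4Q(a')\leq m_x$. Up to a nonzero factor, the coefficient of $t^{4Q(a')}$ is
$$\sum_{n''\in\Z^{g-r}+a''}R_0(a',n'')\ \ee\big(4\,{n''}^t\sigma_{22}(0)n''+8\,n''\cdot z\big),\qquad z=\sigma_{21}(0)a'.$$
As $a''$ varies, these are the values at $z$ of one differential operator of order at most $2$, applied to a basis of the theta functions of order $8$ for $\sigma_{22}(0)$. Such functions generate $2$--jets, since $4\Theta$ is very ample. So if \eqref{claim} fails, the polynomial $R_0(a',\cdot)$ vanishes for all our choices of $a'$. But $\Sigma$ contains $0$ and a basis of $\Q^r$, so a polynomial of degree at most $2$ that vanishes on $\Sigma+\Sigma$ is zero. We get $R_0=0$, a contradiction. This proves \eqref{claim}.

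\emph{Conclusion.} Put $\xi'=\xi-\xi(f)/(8f)$. Then
$$f\cdot\xi\big(\vartheta_{a_1}\cdots\vartheta_{a_8}/f\big)=\sum_i(\xi'\vartheta_{a_i})\prod_{j\neq i}\vartheta_{a_j},$$
and by hypothesis this has nonnegative order. All $\vartheta_a$ have nonnegative order, and by the expansion above some $\vartheta_b$ with $b'=0$ has order $0$. Using first $\vartheta_b^8$ and then $\vartheta_a\vartheta_b^7$, we find that every $\xi'\vartheta_a$ has nonnegative order. Let $s$ be the largest order of a pole among the coefficients of $\xi'$. Then \eqref{claim} for $\eta=t^s\xi'$ gives $s\leq m_x$.
\end{proof}

\subsection{The answer to Question \ref{q1}}

\begin{proof}[Proof of Theorem \ref{tangent}]
Let $k$ be as in Theorem \ref{spanning}. Let $A_g^\circ$ be the open set where the conclusion of that theorem holds, the automorphism group is $\{\pm1\}$, and neither $f$ nor any even theta constant vanishes.

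The cover $B'\to B$ is Galois, with group $G\subset\Sp(2g,\Z/32\Z)/\{\pm1\}$. We normalize degrees as in Section 3 and put $d=\deg\iota^*\EE$. It is positive because $\iota$ is nonconstant. Let $P$ be $k$ times the divisor of $f$ on $B'$. It is $G$--invariant and has degree $\delta=4kd$. Dividing the forms of Theorem \ref{spanning} by $f^k$ shows that \eqref{span} holds. The map \eqref{Psi} restricts to an element $\Psi\in U_1(Y_8)$. Let $T_0\subset F^{Y_8}$ be the subspace given by Proposition \ref{lift}.

By part (3) of that proposition, $T_0$ is annihilated by the linear relations satisfied by the functions $\Psi(y)$ on $X$. So the elements of $T_0$ are linear forms on the span of these functions. Restricting them to $V$ we get a subspace $T_1\subset V_F^*$. It contains $u\mapsto\partial(u|_{B'})$. Moreover $\deg T_1\geq\deg T_0$, since the kernel of $T_0\to T_1$ has nonpositive degree.

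Again by part (3), $T_1$ is annihilated by $1\in V$ and by the differentials of all quadratic relations among elements of $V$. Indeed these differentials have coefficients in $H^0(B',\OO(P))$ and they annihilate $\partial\Psi$. By Lemma \ref{derivation}, applied at general points of $B'$, the map $\xi\mapsto(u\mapsto\xi(u))$ identifies $T_1$ generically with a subbundle $T\subset\iota^*\mathcal T$. This subbundle contains the tangent direction of $B'$.

By Lemma \ref{boundary} the identification extends to an injection of sheaves $T_1\to T(D_\infty)$. Hence $\rk T\leq\log_2(24p)$ and
$$\deg T\ \geq\ \deg T_0-64d\rk T\ \geq\ -O(kd)\log_2(24p).$$
Since $k=O(\sqrt{g/\log g})$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal B\to S$ be a covering family of $A_g$ whose general fibre has gonality $p$. Take a dominant component of $\mathcal B\times_{A_g}X$. After resolving, passing to the Stein factorization and shrinking the base, we get a smooth projective family of connected curves $\mathcal B'\to S'$ over a smooth base, with a dominant morphism $\iota:\mathcal B'\to\overline X$. We may assume that the reduced preimage $E$ of the boundary is \'etale over $S'$. Theorem \ref{tangent} applies to the general fibre $B'$. Let $T$ be the subbundle it provides.

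The logarithmic differential $T_{\mathcal B'}(-\log E)\to\iota^*\mathcal T$ is generically surjective along $B'$. On $B'$ the quotient of its source by $T_{B'}(-E)$ is a trivial bundle, and $T_{B'}(-E)$ maps into $T$. So $\iota^*\mathcal T/T$ is generically generated by global sections on $B'$, and its degree is nonnegative. Therefore
$$\deg T\ \leq\ \deg\iota^*\mathcal T\ =\ -(g+1)\deg\iota^*\EE .$$
Since $\deg\iota^*\EE>0$, Theorem \ref{tangent} gives
$$g+1\ \leq\ c_0\sqrt{g/\log g}\ \log_2(24p).$$
This proves the theorem.
\end{proof}

\begin{corollary}\label{cor:final}
There is $c>0$ such that, for large $g$, each of the following numbers is at least $\exp(c\sqrt{g\log g})$:
\begin{enumerate}
\item the geometric genus of any curve through a very general point of $A_g$;
\item the degree of any generically finite dominant map $Z\dashrightarrow Z_0$, where $Z$ is an irreducible variety dominating $A_g$ and $Z_0$ is rationally connected;
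\item the degree of irrationality of $A_g$.
\end{enumerate}
\end{corollary}

\begin{proof}
A curve of genus $h$ has gonality at most $h+1$, which gives (1). For (2), cover $Z_0$ by rational curves passing through a general point in a general direction. The components of their preimages cover $Z$, are not contracted in $A_g$, and have gonality at most the degree of $Z\dashrightarrow Z_0$. Finally (3) is the case $Z=A_g$, $Z_0=\PP^{g(g+1)/2}$ of (2).
\end{proof}

\end{document}
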